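# Uniqueness of tangent functions for two-valued Dirichlet minimizers and $\mathbb Z/2$ harmonic spinors in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that two-valued Dirichlet minimizers on domains in $\mathbb R^3$, as well as $\mathbb Z/2$ harmonic spinors and 1-forms on Riemannian three-manifolds, have a unique tangent function at every singular point, and that the possible degrees of these tangent functions form a discrete set. The proof rests on a description of the Helmholtz energy of a branched cover of the sphere as its branch points collide. Expansions in fractional powers identify all the singular terms in this energy, and a change of variables turns it into a smooth function definable in an o-minimal structure. An epiperimetric inequality follows at every frequency. Uniqueness is also obtained for any number of values, at points where the singular set has finite upper density.

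## 1 Introduction

The subject of this paper is the behavior, near a singular point, of Almgren's $Q$-valued minimizers $u=\{u_1,\dots,u_Q\}$, $u_i\in\mathbb R^n$, of the energy
$$\operatorname{Dir}(u,\Omega)=\int_\Omega\sum_{i=1}^Q|\nabla u_i|^2,\qquad \Omega\subset\mathbb R^3 .$$
Suppose that all the values of $u$ vanish at the origin, and let $S$ be the unit sphere. As $r\to0$, the rescalings
$$u_r(X)=\frac{u(rX)}{\|u(r\,\cdot)\|_{L^2(S)}}\tag{1.1}$$
converge along subsequences to homogeneous minimizers, called *tangent functions*. The problem is to decide whether the limit depends on the subsequence. The same question arises for the $\mathbb Z/2$ harmonic spinors and 1-forms of Taubes, which describe the degeneration of solutions of gauge-theoretic equations [16, 17]. We prove that the limit is unique for $Q=2$ and for all $\mathbb Z/2$ harmonic spinors in dimension three, with no assumption on the tangent function or on the singular set. Precise statements are given in Section 3.

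The main difficulty is that a tangent function is typically singular along rays. The branch points of $u_r$ on $S$ may move, split and merge as $r$ varies. The rescalings are therefore not sections of a fixed bundle, and Simon's theorem [14] does not apply. The space of $Q$-tuples is moreover positively curved, so the energy has no convexity to offer in compensation.

Earlier work on these questions includes that of Almgren [2] (published in 2000: monotonicity of the frequency, codimension two of the singular set); Chang [3] and De Lellis and Spadaro [5] (1988, 2011: uniqueness in dimension two); Krummel and Wickramasekera [9] (2013, 2017: uniqueness at almost every point for the codimension-two measure); and De Lellis, Marchese, Spadaro and Valtorta [4] (2018: rectifiability and measure bounds). For spinors, Taubes [17] established subsequential convergence, Zhang [21] proved rectifiability of the zero set, and Taubes and Wu [18] constructed homogeneous examples branched along several rays. The almost-everywhere results do not reach vertices of this kind. In related problems, uniqueness is known for particular tangent functions, such as half-space solutions of degree $7/2$ [13] and triple junctions [12]. To our knowledge, uniqueness at every singular point has remained open in dimension three.

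Our starting point is an idea of Akhmetgaliyev and Bruno [1], who studied the Helmholtz equation near a Dirichlet–Neumann junction. On a straight boundary, reflection turns such a junction into a two-valued branch point. They map a neighborhood of the junction conformally onto a model domain, expand in half-integer powers, and examine whether logarithms arise. The expansion then suggests a variable in which the singular quantity is smooth. We apply these steps to the dependence of the energy on the *positions* of colliding branch points. Non-integer exponents produce no logarithms, integer exponents produce only $q\log q$ and $1/\log q$, where $q$ is a ratio of scales, and the substitution $q=e^{-1/\tau^2}$ makes the energy smooth. The expansions we need are proved here, and no theorem of [1] is used.

Other ideas are borrowed as well. The description of collisions by trees goes back to Fulton and MacPherson [8]. Lanza de Cristoforis [11] treats logarithmic terms as independent analytic variables. The derivation of epiperimetric inequalities from Łojasiewicz inequalities follows Engelstein, Spolaor and Velichkov [7].

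Section 2 collects the known results that we use, and Section 3 states the main theorems and introduces the quantity to be estimated. Section 4 determines the singular structure of the energy at collisions. Section 5 deduces the epiperimetric inequality, Section 6 proves the main theorems, and Section 7 records what remains open. Appendix A treats the variational properties of spinors.

## 2 Preliminaries

Let $B_r\subset\mathbb R^3$ be the ball of radius $r$ about the origin, and let $B=B_1$. We write $\mathcal A_Q$ for the space of unordered $Q$-tuples in $\mathbb R^n$ with the matching distance, and $0$ for $Q$ copies of the origin. Sobolev spaces, traces and chain rules are as in [5]. A two-valued map is *symmetric* if its values have the form $\{w,-w\}$.

The following facts about minimizers on connected domains in $\mathbb R^3$ are proved in [2, 5].

1. Minimizers with prescribed trace exist. They are continuous in the interior, and $|u|^2$ is subharmonic. A sequence of minimizers bounded in $W^{1,2}$ has a subsequence converging to a minimizer, locally uniformly and with local convergence of the energies.
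2. The average of the values of a minimizer is harmonic, and subtracting it yields a minimizer.
3. Outside a closed set $\operatorname{Sing}u$ of dimension at most one, $u$ consists locally of $Q$ harmonic functions, any two of which are either identical or everywhere distinct. For a symmetric minimizer $u\not\equiv0$ we have $\operatorname{Sing}u=\{u=0\}$.
4. For $u\not\equiv0$, the frequency $r\operatorname{Dir}(u,B_r)/\int_{\partial B_r}|u|^2$ is nondecreasing in $r$. It is constant exactly when $u$ is homogeneous, and it then equals the degree.

We also need the scale-invariant estimate behind the main result of [4].

**Theorem 2.1** ([4, Section 2]). *There is $r_*>0$ with the following property. If $u\not\equiv0$ is a symmetric minimizer on $B$, with $u(0)=0$ and frequency at most $\Lambda$ at $r=1$, then $\mathcal H^1(\{u=0\}\cap B_{r_*})\le C(n,\Lambda)$.*

Let $M$ be a smooth Riemannian three-manifold, and let $D$ be the Dirac operator of a Dirac bundle of real rank $n$ over $M$. A *$\mathbb Z/2$ harmonic spinor* is a solution $\psi$ of $D\psi=0$ on the complement of a closed set $Z$, twisted by a flat Euclidean line bundle. One requires that $|\nabla\psi|\in L^2_{\rm loc}(M)$ and that $|\psi|$ extend continuously by zero to $Z$. The case $D=d+d^*$ includes $\mathbb Z/2$ harmonic 1-forms. In normal coordinates about a point and a radially parallel orthonormal frame, $u=\{\psi,-\psi\}$ is a symmetric two-valued map.

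A set or function is called *definable* if it is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [6]. In particular, compositions of rational functions, the exponential, and analytic functions restricted to compact boxes are definable.

A nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ is *admissible* if $\int_0^1ds/\omega(s)<\infty$. We set $\omega(0)=0$. The class of admissible functions contains $\sqrt s$ and is closed under finite minima and under rescaling of either variable. Since $s/\omega(s)\le\int_0^s1/\omega$, every admissible $\omega$ satisfies
$$\omega(s)/s\to\infty\qquad\text{as }s\to0.\tag{2.1}$$

**Theorem 2.2** (Kurdyka [10, Theorem 1]). *If $G$ is a definable $C^1$ function on a bounded open set, then there is an admissible $\omega$ such that $|\nabla G|\ge\omega(|G|)$ wherever $|G|$ is sufficiently small.*

Kurdyka's statement is that $|\nabla(\Psi\circ G)|\ge c>0$ where $G$ is small and positive, for some positive, increasing, definable $C^1$ function $\Psi$. The derivative $\Psi'$ is monotone near zero. We take $\omega=c/\Psi'$ if it is decreasing and $\omega$ constant otherwise, and we apply this to both $G$ and $-G$.

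**Remark 2.3.** The following conventions are used throughout.

(i) The symbol $\|\cdot\|$ denotes the $L^2$ norm on $S$ or on a cover of $S$. Constants $C$ may change from line to line.

(ii) A *cover* is a $Q$-sheeted covering space $\Sigma$ of $S\setminus E$, with $E$ finite, equipped with the pulled-back metric. It need not be connected. All points of $E$ are called branch points, even those with trivial monodromy.

(iii) A function $f\in H^1(\Sigma;\mathbb R^n)$ defines, by listing its values on each fiber, a map $v\in W^{1,2}(S,\mathcal A_Q)$ with the same norm and energy. We say that $v$ is *carried by* $\Sigma$.

## 3 Tangent functions and the excess

Our main results are the following.

**Theorem 3.1.** *Let $u\not\equiv0$ be a $Q$-valued minimizer on $B\subset\mathbb R^3$ with $u(0)=0$. Assume that $Q=2$, or that*
$$\limsup_{r\to0}\ r^{-1}\mathcal H^1(\operatorname{Sing}u\cap B_r)<\infty.\tag{3.1}$$
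*Then $u_r$ converges locally uniformly as $r\to0$.*

**Theorem 3.2.** *Let $\psi$ be a $\mathbb Z/2$ harmonic spinor on a Riemannian three-manifold. Consider $u=\{\psi,-\psi\}$ about any point near which $\psi\not\equiv0$. Then $u_r$ converges in $L^2_{\rm loc}(\mathbb R^3)$, as $r\to0$, to a nonzero homogeneous map.*

**Theorem 3.3.** *For each $n$, the degrees of the nonzero homogeneous minimizers $\mathbb R^3\to\mathcal A_2(\mathbb R^n)$ have no finite accumulation point. In particular, this holds for homogeneous $\mathbb Z/2$ harmonic spinors and 1-forms on $\mathbb R^3$.*

**Corollary 3.4.** *The singular set of a two-valued minimizer in dimension three is a locally finite union of sets, each of which is contained, near each of its points, in a single $C^1$ arc.*

The proofs use a boundary-adjusted energy of Weiss type [19]. Fix $\kappa\ge0$, and put $\lambda=\kappa(\kappa+1)$ and $a=2\kappa+1$. For $v\in W^{1,2}(S,\mathcal A_Q)$ define
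$$F(v)=\|\nabla v\|^2-\lambda\|v\|^2,\qquad W(v)=\min_{w|_S=v}\operatorname{Dir}(w,B)-\kappa\|v\|^2 ,$$
and define the *excess* by
$$\mathcal E(v)=F(v)-aW(v).$$

The homogeneous extension of $v$ of degree $\mu\ge0$ has energy $(\mu^2\|v\|^2+\|\nabla v\|^2)/(2\mu+1)$. The choices $\mu=\kappa$ and $\mu=\kappa+W(v)$ give, respectively,
$$\mathcal E(v)\ge0,\qquad\text{and}\qquad \mathcal E(v)\ge W(v)^2\quad\text{if }\|v\|=1.\tag{3.2}$$

A *path from $v$* is a map $z\in W^{1,2}((0,T)\times S,\mathcal A_Q)$ with $z(0)=v$. It defines a map on the shell $B\setminus B_{e^{-T}}$ by $w(e^{-s}\theta)=e^{-\kappa s}z(s,\theta)$. An integration by parts in $s$ shows that the energy of $w$ is
$$\int_0^Te^{-as}\big(\|\dot z\|^2+F(z)\big)\,ds+\kappa\|v\|^2-\kappa e^{-aT}\|z(T)\|^2.\tag{3.3}$$
Filling the inner ball with a minimizer, we obtain
$$W(v)\le\int_0^Te^{-as}\big(\|\dot z\|^2+F(z)\big)\,ds+e^{-aT}W(z(T)).\tag{3.4}$$
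If $z(T)\in W^{1,2}(S,\mathcal A_Q)$ and the path is continued by $z(s)=z(T)$ for $s>T$, then (3.2) and (3.4) yield
$$-\frac{\mathcal E(v)}a\le\int_0^\infty e^{-as}\big(\|\dot z\|^2+F(z)-F(v)\big)\,ds.\tag{3.5}$$
A lower bound for the excess thus follows from any path along which $F$ decreases at a small cost in $L^2$ speed.

## 4 Singularities of the energy at collisions of branch points

Fix $Q\ge2$, $n$, $\lambda$ and $k\ge1$, and put $L=Q!$. For $0<q<1$ define
$$y(q)=\big(q^{1/L},\ q\log q,\ 1/\log q\big).$$
Under the substitution $q=e^{-1/\tau^2}$, the vector $y$ becomes an even, definable, $C^\infty$ function of $\tau\in\mathbb R$ that vanishes at $\tau=0$.

**Theorem 4.1.** *There are finitely many families of covers $\Sigma_p$, each parametrized by a set*
$$\mathcal P_{2b}=\{p=(\gamma,\tau):\ |\gamma-\gamma^*|<2b,\ \ \tau\in(0,2b)^l\},$$
*such that every cover with at most $k$ branch points is, up to a rotation and the addition of branch points, some $\Sigma_p$ with $p\in\mathcal P_b$. For each family there are functions $U(p,x)\in H^1(\Sigma_p;\mathbb R^n)$, linear in a variable $x\in\mathbb R^d$, with the following properties.*

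*(a) The function $G(p,x)=F(U(p,x))$ is a quadratic form in $x$. Its coefficients are analytic functions of $\gamma$ and the vectors $y(e^{-1/\tau_i^2})$, on a neighborhood of the closure of their range. In particular, $G$ extends to $\tau\in[-2b,2b]^l$ as a definable $C^\infty$ function that is even in each $\tau_i$.*

*(b) Every bounded $f\in H^1(\Sigma_p;\mathbb R^n)$ has an $F$-orthogonal decomposition $f=U(p,x)+f_1$ with*
$$|x|\le C(\|\nabla f\|+\sup|f|),\qquad \|f_1\|^2\le CF(f_1).$$

*(c) Along a segment $(p(s),x(s))$ in $\mathcal P_{2b}\times\mathbb R^d$, the $Q$-valued maps defined by $U$ form a path $z$ with*
$$\|\dot z\|\le C(|\dot x|+|x||\dot p|).$$

The constants are independent of $p$, and so remain bounded as branch points collide. The proof uses a decomposition of the sphere into bodies and necks (Section 4.1) and expansions in the necks (Section 4.2).

### 4.1 Conformal mappings

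A *stereographic coordinate* is a complex coordinate $\zeta$ on $S$ in which the metric is $4|d\zeta|^2/(1+|\zeta|^2)^2$.

Consider a finite rooted tree with $k$ leaves, and call a vertex *inner* if it is neither the root nor a leaf. Attach a number $\gamma_I\in\mathbb C$ to every vertex $I$ other than the root, and a number $q_I=e^{-1/\tau_I^2}$ to every inner vertex. Let $\varepsilon>0$.

For the root $J$, set $\delta_J=1$ and let $\zeta_J$ be a fixed stereographic coordinate. For a child $I$ of a vertex $J$, set recursively
$$\xi_I=\frac{\zeta_J-\gamma_I}{1+\delta_J^2\bar\gamma_I\zeta_J},\qquad\text{and, if $I$ is inner,}\quad \zeta_I=\frac{\xi_I}{\varepsilon q_I},\quad\delta_I=\varepsilon q_I\delta_J .$$
The coordinate $\delta_J\xi_I$ is obtained from $\delta_J\zeta_J$ by a rotation of $S$. Hence all the coordinates $\delta_J\zeta_J$ and $\delta_J\xi_I$ are stereographic. We define:

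- the *branch point* of a leaf $I$, as the point $\xi_I=0$;
- the *neck* of an inner vertex $I$, as the annulus $\varepsilon q_I<|\xi_I|<\varepsilon$;
- the *body* of an inner vertex $J$, as the disc $|\zeta_J|\le1$ minus the discs $|\xi_I|<\varepsilon$ of its inner children.

The body of the root is defined in the same way, starting from all of $S$.

A *center* is a tree together with values $\gamma_I^*$ that are distinct for siblings and satisfy $|\gamma_I^*|\le1/2$ unless the parent of $I$ is the root. Let $\xi_I^*$ be the function of $\zeta_J$ obtained by setting $\gamma=\gamma^*$ and all $q$'s equal to zero. These functions define the *reference bodies*.

Given a center, choose $\varepsilon$ so small that the discs $|\xi_I^*|\le3\varepsilon$ of siblings are bounded and disjoint, and lie in $|\zeta_J|<1$ when the parent $J$ is inner. We also require $\lambda\varepsilon^2\le1/2$ and $\varepsilon<r_0/2$, with $r_0$ from Lemma 4.2.

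Let $\chi$ be a smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
$$\Phi_J(\zeta)=\zeta+\sum_{I\text{ child of }J}\chi\Big(\frac{|\xi_I^*(\zeta)|}\varepsilon\Big)\left(\frac{\xi_I^*(\zeta)+\gamma_I}{1-\delta_J^2\bar\gamma_I\xi_I^*(\zeta)}-\zeta\right).$$
As a $C^1$ map, $\Phi_J$ depends real-analytically on $(\gamma,\delta_J)$, and it is the identity at the center. For $p\in\mathcal P_{2b}$ with $b$ small, it is therefore a diffeomorphism. It takes the reference body onto the body, and the points $\gamma_I^*$ of the leaves to the branch points. It also preserves the angular coordinates on the boundary circles.

Consequently, every cover with these branch points is obtained by gluing fixed covers of the reference bodies to cyclic covers of the necks. There are finitely many ways to do so, and they do not depend on $p$. Each defines a family $\Sigma_p$.

### 4.2 Expansions in a neck

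In a stereographic coordinate $re^{i\varphi}$, a neck is an annulus $\delta<r<\rho$, with $\rho=\varepsilon\delta_J$ and $\delta=q\rho$. On a cyclic cover of degree at most $Q$, the angular modes have frequencies $\nu\in\{0,1/L,2/L,\dots\}$. The equation $\Delta f+\lambda f=0$ separates into
$$(r\partial_r)^2f_\nu-\nu^2f_\nu+Vf_\nu=0,\qquad V=\frac{4\lambda r^2}{(1+r^2)^2}.\tag{4.1}$$

**Lemma 4.2.** *There are $r_0,r_1,C>0$, depending only on $\lambda$ and $Q$, such that for $\rho<r_0/2$ and $|y(q)|<r_1$ the Dirichlet problem for (4.1) on $[\delta,\rho]$ is uniquely solvable, and the following hold.*

*(i) Let $M_\nu$ be the matrix taking $(f_\nu(\rho),f_\nu(\delta))$ to $(r\partial_rf_\nu(\rho),-r\partial_rf_\nu(\delta))$. Then $M_\nu$ is the value at $(\rho,y(q))$ of a function that is holomorphic on $\{|\rho|<r_0/2,\ |y|<r_1\}$ and satisfies $|M_\nu-\nu\,\mathrm{Id}|\le C$ there.*

*(ii) Let $f$ solve $\Delta f+\lambda f=0$ on the cover of the neck, with Dirichlet data $g$. If $g$ is held fixed as a function of the angle, then*
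$$\|f\|+\|\partial_\rho f\|\le C\|g\|_{H^{1/2}},\qquad \|\delta\,\partial_\delta f\|\le\frac{C\rho}{\log^2q}\,\|g\|_{H^{1/2}} .$$

*Proof.* We work in the Banach algebra of series $A=\sum_jA_jr^{2j}$ with norm $|A|_*=\sum_j|A_j|r_0^{2j}$. Note that $|V|_*\le Cr_0^2$.

The function $r^\nu A$, with $A_0=1$, solves (4.1) if $4j(j+\nu)A_j=-(VA)_j$ for $j\ge1$. For small $r_0$, the contraction principle gives a solution with
$$|A-1|_*+|rA'|_*\le Cr_0^2/(1+\nu).$$

For $\nu>0$ we seek a second solution $r^{-\nu}B+\ell\,r^\nu A\log r$ with $B_0=1$. This requires
$$4j(j-\nu)B_j=-\big(VB+2\ell\,r^{2\nu}(\nu A+rA')\big)_j .$$
If $\nu$ is not an integer, the factor on the left never vanishes for $j\ge1$. We then take $\ell=0$, and no logarithm occurs. If $\nu$ is an integer, we take $B_\nu=0$ and $\ell=-(VB)_\nu/(2\nu)$, which satisfies the equation with $j=\nu$.

In both cases the series on the right is linear in $B$ and has norm at most $Cr_0^2|B|_*$. Moreover $j|j-\nu|\ge(1+\nu)/(3L)$ for $j\ge1$, $j\ne\nu$. The contraction principle therefore gives a solution with
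$$|B-1|_*+|\ell|r_0^{2\nu}\le Cr_0^2/(1+\nu).$$

For $\nu=0$ the second solution is $A\log r+B$, where $B_0=0$ and $4j^2B_j=-(VB+2rA')_j$. Here $|B|_*\le Cr_0^2$.

In the variable $\sigma=r/\rho\in[q,1]$, we obtain the solutions $g_+=\sigma^\nu A(\rho\sigma)$ and
$$g_-=\begin{cases}(q/\sigma)^\nu B(\rho\sigma)+\ell\rho^{2\nu}q^\nu\sigma^\nu A(\rho\sigma)\log\sigma,&\nu>0,\\[2pt] \big(A(\rho\sigma)\log\sigma+B(\rho\sigma)\big)/\log q,&\nu=0.\end{cases}$$

We have $q^\nu=y_1^{L\nu}$ and $1/\log q=y_3$, while $q^{2\nu}\log q=y_1^{L(2\nu-1)}y_2$ for integers $\nu\ge1$. The values of $g_\pm$ and $\sigma\partial_\sigma g_\pm$ at $\sigma=1$ and $\sigma=q$ are thus holomorphic functions of $(\rho,y)$.

For $\nu>0$, the matrix of boundary values of $(g_+,g_-)$ is $\mathrm{Id}+O\big((r_0^2+r_1)/(1+\nu)\big)$, and the matrix of outward derivatives is $\nu\,\mathrm{Id}+O(1)$. For $\nu=0$, the first matrix is within $O(r_0^2+r_1)$ of $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and the second is bounded. For small $r_0$ and $r_1$, this proves solvability and (i).

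Let $g^{\rm out}$ and $g^{\rm in}$ be the solutions with boundary values $(1,0)$ and $(0,1)$. The formulas above give $|g^{\rm out}|\le C\sigma^\nu$. They give $|g^{\rm in}|\le C(q/\sigma)^\nu$ for $\nu>0$, and $|g^{\rm in}|\le C(1+|\log\sigma|)/|\log q|$ for $\nu=0$. We integrate against $\rho^2\sigma\,d\sigma$, using $\sigma\le\sigma^{1/L-1}$ for the middle estimate, and find
$$\|g^{\rm out}\|^2\le\frac{C\rho^2}{1+\nu},\qquad \|g^{\rm in}\|^2\le\frac{C\rho^2q^{1/L}}{1+\nu}\ \ (\nu>0),\qquad \|g^{\rm in}\|^2\le\frac{C\rho^2}{\log^2q}\ \ (\nu=0).$$

Differentiation of the boundary conditions gives
$$\rho\,\partial_\rho f_\nu=-(r\partial_rf_\nu)(\rho)\,g^{\rm out},\qquad \delta\,\partial_\delta f_\nu=-(r\partial_rf_\nu)(\delta)\,g^{\rm in}.$$
By (i), both coefficients are at most $C(1+\nu)$ times the size of the data of the mode. For $\nu=0$, the second coefficient is at most $C/|\log q|$ times this size, because $|\sigma\partial_\sigma g_\pm|\le C/|\log q|$ at $\sigma=q$. Summing over the orthogonal modes and using $q^{1/L}\le C/\log^4q$, we obtain (ii). ∎

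### 4.3 Proof of Theorem 4.1

Fix a center and one of its families. Let $\mathcal X$ be the direct sum of the spaces $H^1(\,\cdot\,;\mathbb R^n)$ of the covers of the reference bodies. We use the round metric on the body of the root and the metric $|d\zeta_J|^2$ on the others. The space $\mathcal X$ does not depend on $p$.

For $\phi\in\mathcal X$, define $P_p\phi\in H^1(\Sigma_p;\mathbb R^n)$ as $\phi\circ\Phi_J^{-1}$ on the bodies, and as the solution of $\Delta f+\lambda f=0$ with matching boundary values on the necks. Lemma 4.2(ii) gives $\|P_p\phi\|\le C\|\phi\|_{\mathcal X}$.

*Proof of (a).* The contribution of a body to $F(f)$ is
$$\int\Big(|\nabla_\zeta f|^2-\frac{4\lambda\delta_J^2}{(1+\delta_J^2|\zeta|^2)^2}|f|^2\Big)\,d^2\zeta .$$
After pulling back by $\Phi_J$, its coefficients are analytic in $(\gamma,\delta_J)$ with values in $L^\infty$.

The contribution of a neck is $\sum M_\nu\phi_\nu\cdot\phi_\nu$, where the $\phi_\nu$ are the pairs of Fourier coefficients of the traces of $\phi$. The trace theorem gives $\sum(1+\nu)|\phi_\nu|^2\le C\|\phi\|_{\mathcal X}^2$. By Lemma 4.2(i), this contribution is a uniformly bounded holomorphic family of forms on $\mathcal X$.

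Every $\delta_J$ and every $\rho$ is a monomial in the variables $q_I^{1/L}$. Therefore
$$F(P_p\phi)=\mathfrak a_{\mathbf y}(\phi),\qquad \mathbf y=\big(\gamma,(y(q_I))_I\big),$$
where $\mathfrak a_{\mathbf y}$ is a bounded quadratic form on $\mathcal X$ that is analytic in $\mathbf y$ near $\mathbf y^*=(\gamma^*,0)$.

Since $M_\nu\ge-C$ as a quadratic form, $\mathfrak a_{\mathbf y^*}(\phi)$ is bounded below by $\|\phi\|_{\mathcal X}^2$ minus a multiple of the squared $L^2$ norms of $\phi$ and of its traces. These last forms are compact on $\mathcal X$. Hence $\mathcal X=\mathcal X_0\oplus\mathcal X_1$, with $\mathcal X_0\cong\mathbb R^d$ and $\mathcal X_1$ closed, in such a way that $\mathfrak a_{\mathbf y}$ is uniformly coercive on $\mathcal X_1$ for $\mathbf y$ near $\mathbf y^*$.

For $x\in\mathcal X_0$, let $\phi(\mathbf y,x)$ minimize $\mathfrak a_{\mathbf y}$ on $x+\mathcal X_1$. It is linear in $x$. It is analytic in $\mathbf y$, since it is obtained by inverting an analytic family of coercive operators. Set $U(p,x)=P_p\phi(\mathbf y,x)$. Then (a) holds for small $b$.

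*Proof of (b).* Let $\phi\in\mathcal X$ be the pull-back of the restriction of $f$ to the bodies. By conformal invariance, $\|\phi\|_{\mathcal X}\le C(\|\nabla f\|+\sup|f|)$. Let $x$ be the component of $\phi$ in $\mathcal X_0$. Then
$$f=U(p,x)+P_p\phi_1+f_2,$$
where $\phi_1\in\mathcal X_1$ and $f_2$ vanishes on the bodies. By construction, the three terms are mutually $F$-orthogonal.

Coercivity gives $\|P_p\phi_1\|^2\le CF(P_p\phi_1)$. Radial integration from the outer boundary of each neck gives $\|f_2\|^2\le\varepsilon^2\|\nabla f_2\|^2$, and hence $\|f_2\|^2\le CF(f_2)$. Thus (b) holds with $f_1=P_p\phi_1+f_2$.

*Proof of (c).* Along a compact segment, the covers are identified by bi-Lipschitz maps that depend smoothly on $s$. We use $\Phi_J$ on the bodies, and maps affine in $\log r$ on the necks. The pull-back of $U$ is a $C^1$ curve in $H^1$. So $z$ is a path, and $\dot z$ may be computed on each sheet of each body and neck.

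The boundedness of $\mathfrak a_{\mathbf y}$ and $P_p$ gives $\|\nabla U\|\le C|x|$. The curve $\phi(\mathbf y,x)$ has speed at most $C(|\dot x|+|x||\dot p|)$ in $\mathcal X$, and its contribution to $\|\dot z\|$ obeys the same bound.

Points of the reference bodies move on $S$ with speed at most $C|\dot p|$, and so do the rotations that define the neck coordinates. These motions contribute at most $C|\dot p|\,\|\nabla U\|$.

It remains to consider the radii of a neck. We have
$$|\dot\rho|\le C|\dot p|,\qquad \frac{\dot\delta}\delta=\frac{\dot\rho}\rho+\frac{\dot q}q,\qquad \frac{\dot q}{q\log^2q}=2\tau\dot\tau .$$
By Lemma 4.2(ii), their variation contributes at most $C|x||\dot p|$. This proves (c).

*Finitely many families suffice.* Adding branch points, we may assume that there are exactly $k$. Consider a sequence of configurations of $k$ points. After passing to a subsequence and rotating, the points converge to finite limits in the coordinate of the root.

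Group the points according to their limits. A group with one point becomes a leaf. A larger group becomes an inner vertex $I$. In that case we take $\gamma_I$ to be one of its points, and we choose $\delta_I$ so that the maximum of $|\zeta_I|$ over the group is $1/2$. Along a further subsequence, the points of the group converge in the coordinate $\zeta_I$ to at least two distinct limits, and we repeat the construction.

The process terminates. It produces a tree for which $\gamma$ converges to a center and all the ratios $\delta_I/\delta_J$ tend to zero. These data do not depend on $\varepsilon$.

Now choose countably many centers whose balls $|\gamma-\gamma^*|<b$ cover the set of all centers. We have shown that every sequence of configurations has a subsequence that lies, up to rotation, in one of the corresponding sets $\mathcal P_b$. If no finite subcollection contained all configurations, we could choose the $j$-th term of a sequence outside the first $j$ sets and their rotations. This is a contradiction. ∎

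## 5 An epiperimetric inequality via Kurdyka's theorem

**Theorem 5.1.** *Fix $\kappa\ge0$, $Q$ and $n$, and consider either of the following classes of maps $v\in W^{1,2}(S,\mathcal A_Q)$:*

1. *the maps with $\sup|v|\le\Lambda$ that are carried by a cover with at most $k$ branch points, for given $k$ and $\Lambda$;*
2. *for $Q=2$, all symmetric maps with $\|v\|=1$.*

*There are $\epsilon_0>0$ and an admissible $\omega$ such that every $v$ in the class with $|W(v)|\le\epsilon_0$ satisfies*
$$\sqrt{\mathcal E(v)}\ge\omega(|W(v)|).\tag{5.1}$$

*Proof.* Write $\mathcal E=\mathcal E(v)$ and $W=W(v)$. Since $\sqrt s$ is admissible, we may assume that
$$\mathcal E\le\epsilon_1|W|\le\epsilon_1\tag{5.2}$$
for a small constant $\epsilon_1$ of our choice. In particular, $F(v)=\mathcal E+aW$ is bounded, and so is $\|\nabla v\|$.

*Class 1.* By Theorem 4.1, after a rotation, $v$ is defined by $U(p,x)+f_1$ with $p\in\mathcal P_b$ and $|x|\le C$. Moreover $F(v)=G(p,x)+F(f_1)$.

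For $0<\theta\le1$, consider first the path $z(s)=U+(1-\theta s)f_1$, $0\le s\le1$. It satisfies $\|\dot z\|^2\le C\theta^2F(f_1)$ and $F(z)-F(v)\le-\theta sF(f_1)$. By (3.5),
$$-\mathcal E/a\le(C\theta^2-\theta/C)\,F(f_1).$$
Taking $\theta$ small, we obtain
$$0\le F(f_1)\le C\mathcal E.\tag{5.3}$$

For a second path, follow the first one with $\theta=1$ until $s=1$. Then follow the values of $U$ along the segment
$$(p,x)-\theta(s-1)\nabla G(p,x),\qquad 1\le s\le2,$$
with a new small $\theta$. Since $G$ is smooth and even in $\tau_i$, we have $|\partial_{\tau_i}G|\le C\tau_i$. The segment therefore stays in $\mathcal P_{2b}\times\mathbb R^d$ for $\theta$ small, independently of $p$.

The Hessian of $G$ is bounded, so $G$ decreases along the segment by at least $\frac12\theta(s-1)|\nabla G(p,x)|^2$. By Theorem 4.1(c) and (3.5),
$$-\mathcal E/a\le CF(f_1)+(C\theta^2-\theta/C)\,|\nabla G(p,x)|^2 .$$
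Taking $\theta$ small and using (5.3), we conclude that
$$|\nabla G(p,x)|^2\le C\mathcal E,\qquad |G(p,x)-aW|=|\mathcal E-F(f_1)|\le C\mathcal E .$$

By (5.2), $|G(p,x)|$ lies between $a|W|/2$ and $2a|W|$. Theorem 2.2, applied to each of the finitely many functions $G$ on a bounded set of $(p,x)$, now gives (5.1).

*Class 2.* We replace $v$ by a map of the first class with almost the same value of $W$ and with excess at most $C\mathcal E$.

Let $w$ be a minimizer on the shell $B\setminus B_{1/e}$ that agrees, on both boundary spheres, with the homogeneous extension of $v$ of degree $\kappa$. Its average vanishes, so $w$ is symmetric. Let $z(s)$, $0\le s\le1$, be the corresponding path, and set
$$Y(s)=e^{as}\left(\frac{\mathcal E}a+\int_0^se^{-at}\big(\|\dot z\|^2+F(z)-F(v)\big)\,dt\right).$$
By (3.3) and the minimality of $w$, we have $Y(1)\le e^a\mathcal E/a$. By (3.4),
$$R(s):=aY(s)+aW(z(s))-F(v)\ge0 .$$
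Differentiation gives $Y'=R+\|\dot z\|^2+\mathcal E(z)$, a sum of nonnegative terms. Hence
$$0\le Y\le C\mathcal E,\qquad \int_0^1\big(R+\|\dot z\|^2+\mathcal E(z)\big)\,ds\le C\mathcal E.\tag{5.4}$$
In particular, $\|z(s)\|\ge1/2$ for all $s$ if $\epsilon_1$ is small.

The maps $w$ obtained in this way are bounded in $W^{1,2}$. On balls of radius $1/10$ centered in the middle shell $1/3\le s\le2/3$, their $L^2$ norms are bounded below. Otherwise compactness would produce a nonzero symmetric minimizer that vanishes on a ball. Since $|w|^2$ is subharmonic, the frequency of $w$ on these balls is bounded, and $|w|\le C$ on the middle shell.

By Theorem 2.1 and a covering argument, the zero set of $w$ in the middle shell has $\mathcal H^1$ measure at most $C$. By the coarea inequality, the number of zeros of $z(s)$ has integral at most $C$ over $[1/3,2/3]$. In view of (5.4), we can choose $s$ in this interval so that $\tilde v=z(s)$ has at most $k$ zeros, with $k$ independent of $v$, and
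$$\mathcal E(\tilde v)+R(s)\le C\mathcal E .$$

Away from its zeros, the graph of $\tilde v$ is a double cover of the sphere. Thus $\tilde v$ belongs to the first class. Finally,
$$a\,|W(\tilde v)-W|=|R(s)-aY(s)+\mathcal E|\le C\mathcal E .$$
By (5.2), $|W(\tilde v)|$ lies between $|W|/2$ and $2|W|$. So (5.1) for $\tilde v$ implies (5.1) for $v$, with a rescaled $\omega$. ∎

## 6 Convergence of the rescalings

For $u\in W^{1,2}(B,\mathcal A_Q)$ and $t<0$, put
$$h(t)=\|u(e^t\cdot)\|,\qquad v_t=\frac{u(e^t\cdot)|_S}{h(t)},\qquad N(t)=\frac{\operatorname{Dir}(u,B_{e^t})}{e^t\,h(t)^2}.$$
Thus $N$ is the frequency at radius $e^t$.

**Lemma 6.1.** *Suppose that $N(t)\to\kappa$ as $t\to-\infty$. Suppose also that, for $t\le t_0$, we have $h(t)>0$ and*
$$0\le N(t)-\kappa-W(v_t)\le C_0e^t,\tag{6.1}$$
*and that $v_t$ satisfies (5.1) on at least half of every unit interval in $(-\infty,t_0]$. Then $v_t$ converges in $L^2(S)$ as $t\to-\infty$, and $u_r$ converges in $L^2_{\rm loc}$ to the homogeneous extension of degree $\kappa$ of the limit.*

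*Proof.* Decrease $t_0$ so that $|N-\kappa|+e^t$ is small for $t\le t_0$. Differentiation gives, almost everywhere,
$$N'=(h'/h-N)^2+\|\dot v_t\|^2+\|\nabla v_t\|^2-N^2-N .$$
By (6.1), the last three terms add up to $\mathcal E(v_t)-W(v_t)^2+O(e^t)$. For large $C_1$, the function $\beta=N-\kappa+C_1e^t$ therefore satisfies
$$\beta'\ge(h'/h-N)^2+\|\dot v_t\|^2+\big(\mathcal E(v_t)-W(v_t)^2\big)+e^t.\tag{6.2}$$
All four terms are nonnegative, by (3.2). So $\beta$ is positive and increasing, and it tends to zero at $-\infty$. Also $|\beta-W(v_t)|\le C_2e^t$.

Consider a time at which (5.1) holds. If $C_2e^t\ge\beta/2$, then $\beta'\ge\beta/(2C_2)$. Otherwise $W(v_t)\ge\beta/2$, and (2.1) gives $\beta'\ge\frac12\omega(\beta/2)^2$. In both cases $\beta'\ge\omega_1(\beta)^2$ for a fixed admissible $\omega_1$.

Put $\beta_j=\beta(t_0-j)$ and $d_j=\beta_j-\beta_{j+1}$. Either $d_j\ge\beta_j/2$, or $d_j\ge\frac12\omega_1(\beta_{j+1})^2\ge\frac12\omega_1(\beta_j/2)^2$. Thus $\sqrt{d_j}\ge\omega_2(\beta_j)$ for an admissible $\omega_2$. By (6.2) and the Cauchy–Schwarz inequality,
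$$\int_{-\infty}^{t_0}\|\dot v_t\|\,dt\le\sum_j\sqrt{d_j}\le\sum_j\frac{d_j}{\omega_2(\beta_j)}\le\int_0^{\beta(t_0)}\frac{ds}{\omega_2(s)}<\infty.\tag{6.3}$$
Hence $v_t$ converges.

By (6.2), $h'/h-N$ is square integrable, so $h(t+s)/h(t)\to e^{\kappa s}$ locally uniformly in $s$. This gives the convergence of $u_r$ on annuli. Since $u_r$ is bounded in $W^{1,2}(B)$, it also converges in $L^2(B)$. ∎

*Proof of Theorem 3.1.* Suppose first that $Q=2$. Subtracting the average from $u$ gives a symmetric minimizer with the same singular set. If it vanishes identically, that set is empty. Otherwise its frequency is bounded, and Theorem 2.1 at each scale gives (3.1). We may therefore assume (3.1) in all cases.

By the coarea inequality, there is $k$ such that $\partial B_{e^t}$ contains at most $k$ singular points for at least half of the values of $t$ in each unit interval near $-\infty$. For such $t$, the distinct values of $v_t$ form a covering of the punctured sphere, with locally constant multiplicities. Repeating each component according to its multiplicity, we obtain a cover that carries $v_t$ for almost every such $t$.

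Subharmonicity and the bound on the frequency give $\sup|v_t|\le\Lambda$. With $\kappa=\lim N$, condition (6.1) holds with $C_0=0$. Theorem 5.1 for the first class and Lemma 6.1 show that $u_r$ converges in $L^2_{\rm loc}$. By compactness, the convergence is locally uniform. ∎

*Proof of Theorem 3.2.* Lemma A.1 below shows that $h>0$, that $N$ has a finite limit $\kappa$, and that (6.1) holds. For almost every $t$, the map $v_t$ belongs to the second class of Theorem 5.1. Lemma 6.1 applies. ∎

*Proof of Theorem 3.3.* A homogeneous minimizer with nonzero average has integer degree, so it suffices to consider symmetric ones. Fix $\kappa\ge0$, and let $v$ be the normalized trace of a symmetric minimizer of degree $\mu\ne\kappa$. Then $W(v)=\mu-\kappa$ and $\|\nabla v\|^2=\mu(\mu+1)$, so $\mathcal E(v)=(\mu-\kappa)^2$.

If $|\mu-\kappa|\le\epsilon_0$, Theorem 5.1 gives $|\mu-\kappa|\ge\omega(|\mu-\kappa|)$. By (2.1), $\mu$ cannot be arbitrarily close to $\kappa$. Spinors for the flat metric and the trivial connection are minimizers, by Lemma A.1. ∎

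*Proof of Corollary 3.4.* We may assume that $u\not\equiv0$ is symmetric. Let $Z_\kappa$ be the set of zeros at which the frequency tends to $\kappa$. This limit is an upper semicontinuous function of the point. By Theorem 3.3, the sets $Z_\kappa$ therefore form a locally finite family, and each is closed in a neighborhood of each of its points.

Let $X_j\ne X_j'$ be points of $Z_\kappa$ converging to $X\in Z_\kappa$, and let $\phi$ be the tangent function at $X$. The constants in (6.3) depend only on $\kappa$ and $n$. For a fixed, very negative $t_0$, the quantity $\beta(t_0)$ is small at $X$, and hence also at $X_j$ for large $j$. So (6.3) holds uniformly at these points. It follows that the rescalings about $X_j$ at the scale $|X_j'-X_j|$ converge to $\phi$.

At any limit $\xi$ of the directions of $X_j'-X_j$, the map $\phi$ vanishes with frequency at least $\kappa$. By monotonicity, $\phi$ is homogeneous about $\xi$ as well, so it is invariant along $\xi$. There is at most one such line, since the zero set of $\phi$ has dimension at most one.

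Thus the secant lines of $Z_\kappa$ converge at each of its non-isolated points. Near such a point, $Z_\kappa$ is a graph over a closed subset of a line, with convergent difference quotients. Whitney's theorem [20] extends it to a $C^1$ graph. ∎

## 7 Conclusions

After a finite-dimensional reduction, the energy of a branched cover of the sphere is analytic in the shapes of its clusters of branch points and in the quantities $q^{1/L}$, $q\log q$ and $1/\log q$. This fact settles the uniqueness of tangent functions and the discreteness of their degrees for two-valued minimizers and $\mathbb Z/2$ harmonic spinors in dimension three.

For $Q\ge3$ we have not removed hypothesis (3.1). The obstacle is that the estimate of [4] controls only the points where all $Q$ values coincide. The argument also gives no explicit rate of convergence.

## Appendix A: Spinors as minimizers

Write the Weitzenböck formula as $D^2=\nabla^*\nabla+\mathcal R$. For a symmetric two-valued section $\phi$, define
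$$\mathcal F_r(\phi)=\int_{B_r}\big(|\nabla\phi|^2+\langle\mathcal R\phi,\phi\rangle\big)\,d\mathrm{vol},$$
with the integrand summed over the two values. The following lemma extends the familiar argument that complex varieties minimize the Dirichlet energy [2, 15]. The statement on the frequency is due to Taubes [17], and we include a short proof.

**Lemma A.1.** *In the setting of Theorem 3.2, $u$ minimizes $\mathcal F_r$ among symmetric $W^{1,2}$ maps with the same trace. Moreover $h>0$ near $-\infty$, $N$ has a finite limit $\kappa$, and (6.1) holds.*

*Proof.* The truncations $(1-\epsilon/|u|)_+u$ are locally Lipschitz and have bounded energy, so $u\in W^{1,2}$.

For single-valued $W^{1,2}$ sections we have, in the sense of distributions,
$$|D\phi|^2=|\nabla\phi|^2+\langle\mathcal R\phi,\phi\rangle+\operatorname{div}T(\phi),\tag{A.1}$$
where $T$ is bilinear in $(\phi,\nabla\phi)$. Every term is even in $\phi$. So (A.1) holds for a symmetric Lipschitz map away from its zeros.

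To extend it across the zeros, multiply the test function by a cutoff function of $|\phi|/\epsilon$. The resulting error is at most $C\int_{0<|\phi|<\epsilon}|\nabla\phi|^2$, which tends to zero. Lipschitz approximation [5], followed by subtraction of the average, extends (A.1) to all symmetric $W^{1,2}$ maps. If $\phi=u$ outside $B_r$, we obtain
$$\mathcal F_r(\phi)-\mathcal F_r(u)=\int_{B_r}|D\phi|^2\ge0 .$$

In our coordinates and frame, the Poincaré inequality gives
$$|\mathcal F_r(\phi)-\operatorname{Dir}(\phi,B_r)|\le Cr\Big(\operatorname{Dir}(\phi,B_r)+\int_{\partial B_r}|\phi|^2\Big).\tag{A.2}$$
If $u$ vanished on a small sphere $\partial B_r$, minimality and (A.2) would force $u=0$ in $B_r$. Hence $h>0$.

Let $w(t)=u(e^t\cdot)|_S$, and write the volume element as $r^2J\,dr\,d\theta$. Set
$$H=\int_S|w|^2J,\qquad K=\int_S|\dot w|^2J,\qquad \mathcal D=e^{-t}\mathcal F_{e^t}(u).$$
Then $(e^t\mathcal D)'=e^t(K+P)$, where $P$ collects the tangential and zeroth-order terms.

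The variations $(1+\epsilon\chi(t))w$ give $\mathcal D=\int_S\langle w,\dot w\rangle J$. The variations $w(t+\epsilon\chi(t))$ give
$$\big(e^t(P-K)\big)'=e^t(K+P)+O\big(e^{2t}(K+P+H)\big).$$
The function $e^t(P-K)$ is integrable at $-\infty$. Integrating from $-\infty$ and using Hardy's inequality, we find $P-K=\mathcal D+O(e^t(\mathcal D+H))$. Hence
$$\mathcal D'=2K+O\big(e^t(\mathcal D+H)\big),\qquad H'=2\mathcal D+O(e^tH).$$

Since $\mathcal D^2\le KH$, the function $\log(1+\mathcal D/H)+Ce^t$ is nondecreasing. It is bounded below by (A.2). So $\mathcal D/H$ has a finite limit $\kappa$ at $-\infty$, and by (A.2) so does $N$.

Finally, compare $u$ with a Dirichlet minimizer on $B_{e^t}$ that has the same trace. This minimizer is symmetric, and (A.2) gives (6.1). ∎
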